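\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fr}{\mathfrak{f}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title{On the set of tuples satisfying a word in a finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ab\'{e}rt proved that the tuples generating a solvable subgroup of a finite
group are the solutions of a single word. We determine all classes of groups
that can replace the solvable ones in this theorem. We then show that its main
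consequence, a word in many letters that no generating tuple satisfies, already
occurs in $p$-groups.

In particular, for every prime $p$ there are arbitrarily large finite
$p$-groups $G$ in which some word is satisfied with probability at most
$\exp(-|G|^{1/(\log\log|G|)^{2}})$. This disproves Amit's conjecture that the
probability is at least $1/|G|$. For solvable groups we reach
$\exp(-|G|^{1/90})$, so the lower bound of Nikolov and Segal is sharp up to the
power of $|G|$ in the exponent.
\end{abstract}

\section{Introduction}

Let $G$ be a finite group and let $w$ be an element of the free group $F_n$. A
tuple $t\in G^n$ \emph{satisfies} $w$ if $w(t)=1$, and $P(G,w)$ is the
proportion of tuples that do so. Ab\'{e}rt \cite{abert} proved that for all $G$
and $n$ some $w\in F_n$ is satisfied exactly by the tuples that generate a
solvable subgroup. We begin by finding the full range of this theorem. Recall
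that a \emph{formation} is a class of finite groups closed under quotients and
finite subdirect products.

\begin{theorem}
\label{classes}Let $\X$ be a nonempty class of finite groups, closed under
isomorphism. The following are equivalent.

\emph{(a)} For every finite group $G$ and every $n$ there is a word $w\in F_n$
that is satisfied by $t\in G^n$ if and only if $\langle t\rangle\in\X$.

\emph{(b)} $\X$ is a formation, and $H\in\X$ whenever $H/A\in\X$ for an abelian
normal subgroup $A$ of the finite group $H$.
\end{theorem}

Thus a single word detects $p$-solvability, or the property that all nonabelian
composition factors lie in a prescribed set. It cannot in general detect
nilpotency or supersolvability.

For non-solvable $G$, Ab\'{e}rt's word is satisfied by no generating tuple,
however large $n$ is, and so $P(G,w)$ can be arbitrarily small. For solvable
$G$ his theorem gives no information. Here Nikolov and Segal \cite{NS} proved
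that
\begin{equation}
P(G,w)\geq p^{-|G|}\quad\text{for all }w,  \label{ns}
\end{equation}
where $p$ is the largest prime dividing $|G|$.

For nilpotent groups much more was expected. Amit conjectured that
$P(G,w)\geq 1/|G|$ (see \cite{abert} and \cite[Question 24]{nik}), and Ashurst
proposed the same bound for every nonempty fibre of $w$ (see \cite{CIT}).
Amit's bound holds for words in two letters by Solomon's theorem \cite{sol},
and in class $2$ by Levy \cite{levy} and by I\~{n}iguez and Sangroniz
\cite{IS}. Further cases of the two conjectures are treated in
\cite{CCT,CIT,HTV,KK}. Our main result says that words like Ab\'{e}rt's exist
in $p$-groups, in a very large number of letters.

\begin{theorem}
\label{pgroup}For every prime $p$ there is $d$ with the following property. For
all large $k$ there exist a $d$-generated group $G$ of order $p^{dk}$, an
integer $n\geq |G|^{1/(\log\log|G|)^2}$ and a word $w\in F_n$ such that no
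generating $n$-tuple of $G$ satisfies $w$, and
\begin{equation*}
P(G,w)\leq\exp\left(-|G|^{1/(\log\log|G|)^{2}}\right).
\end{equation*}
\end{theorem}

\begin{corollary}
The conjectures of Amit and Ashurst fail for $p$-groups, for every prime $p$.
There is not even a constant $C$ such that $P(G,w)\geq\exp(-(\log|G|)^C)$ for
all large $p$-groups $G$ and all words $w$.
\end{corollary}

By Theorem \ref{pgroup} and (\ref{ns}), for fixed $p$ the smallest value of
$P(G,w)$ over $p$-groups of order at most $p^m$ is $\exp(-\exp(m^{1-o(1)}))$.
The conjectured value was $p^{-m}$. If a second prime is allowed, the iterated
logarithm in Theorem \ref{pgroup} can be removed.

\begin{theorem}
\label{solv}For every $n\geq8$ there exist a $4$-generated solvable group $G$
of order less than $n^{90}$ and a word $w\in F_n$ such that no generating
$n$-tuple of $G$ satisfies $w$, and
\begin{equation*}
P(G,w)\leq e^{-n}\leq\exp\left(-|G|^{1/90}\right).
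\end{equation*}
The group $G$ has a normal $2$-subgroup of index $3$.
\end{theorem}

So in (\ref{ns}) one cannot replace $|G|$ by $|G|^{o(1)}$. We have not
optimized the number $90$. We do not know whether the second prime is needed.

\bigskip

\noindent\textbf{Question 1. }\textit{Given a prime $p$, is there $c>0$ such
that infinitely many $p$-groups $G$ admit a word $w$ with
$P(G,w)\leq\exp(-|G|^c)$?}

\bigskip

Ab\'{e}rt also showed that the numbers $P(G,w)$ are dense in $[0,1]$ if $G$ is
non-solvable and all its proper quotients are solvable. The second hypothesis
can be dropped, while the first is necessary by (\ref{ns}).

\begin{theorem}
\label{dense}For every finite non-solvable group $G$, the numbers $P(G,w)$,
where $w$ runs over all words, are dense in $[0,1]$.
\end{theorem}

Theorems \ref{classes} and \ref{dense} develop Ab\'{e}rt's idea of choosing the
word inside a perfect subgroup of a subdirect product. A solvable group offers
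no such subgroup. Instead, we write down a word that counts, modulo $p^M$,
certain witnesses to the fact that a tuple generates. The count is nonzero when
it lies strictly between $0$ and $p^M$. Counting with power sums and then
iterating is the method that Arkhipov and Karatsuba \cite{AK} and Lewis and
Montgomery \cite{LM} used to construct $p$-adic forms without nontrivial zeros.
The new difficulty is that a word commutes with conjugation, so there is no
fixed element whose powers could record the count. Lemmas \ref{start} and
\ref{compress} overcome this.

\section{Proofs}

For $t\in G^n$ let $\varphi_t:F_n\rightarrow G$ be evaluation at $t$. We start
with a relative form of one half of Theorem \ref{classes}.

\begin{lemma}
\label{residual}Let $\X$ satisfy condition \emph{(b)} of Theorem \ref{classes},
let $G$ be a finite group and let $U\leq F_n$. Then there is $w\in U$ that is
satisfied by $t\in G^n$ if and only if $\varphi_t(U)\in\X$.
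\end{lemma}

\begin{proof}
Let $Q$ be the image of $U$ in $\prod_{t\in G^n}G$ under the maps $\varphi_t$,
and let $K_t\leq Q$ be the kernel of the projection to the coordinate $t$. Let
$R$ be the smallest normal subgroup of $Q$ with $Q/R\in\X$. Then
$\varphi_t(U)\in\X$ if and only if $R\leq K_t$.

By (b) we have $Q/R'\in\X$, so $R$ is perfect. Its quotients by its distinct
maximal normal subgroups are therefore nonabelian simple, and $R$ maps onto
their direct product. Hence some $g\in R$ lies in no proper normal subgroup of
$R$. Now $g\in K_t$ if and only if $R\leq K_t$, so any preimage $w\in U$ of $g$
will do.
\end{proof}

\bigskip

\begin{proof}[Proof of Theorem \ref{dense}]
Let $R$ be the solvable radical of $G$, let $u_r$ be the left-normed commutator
of $r$ distinct letters, and put $q_r=P(G/R,u_r)$. Since $G/R$ is not nilpotent,
$q_r<1$. Since $u_r$ vanishes when any letter does, $q_r\rightarrow1$. So the
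numbers $q_r^k$ ($r,k\geq1$) are dense in $[0,1]$.

Fix $r$ and $k$, and let $n\geq rk$. Let $U$ be the normal closure in $F_n$ of
$k$ copies of $u_r$ on disjoint sets of letters. Apply Lemma \ref{residual} to
the class of solvable groups. A tuple generating $G$ satisfies the resulting
word $w$ if and only if all $k$ copies take values in $R$. Thus
$|P(G,w)-q_r^k|$ is at most the probability that $n$ random elements fail to
generate $G$, which tends to $0$ as $n\rightarrow\infty$.
\end{proof}

\bigskip

\begin{proof}[Proof of Theorem \ref{classes}]
Lemma \ref{residual} with $U=F_n$ shows that (b) implies (a).

Assume (a). Let $N_1,N_2$ be normal in a finite group $H$, let $t$ generate
$H$, and take the word $w$ belonging to $H\times H/N_1\times H/N_2$. Then
$H\in\X$ if and only if $w(t)=1$, and $H/N_i\in\X$ if and only if $w(t)\in N_i$.
It follows that $\X$ is a formation.

Now let $K=H/A\in\X$ with $A$ abelian, and let $G=A\wr K=B\rtimes K$ be the
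regular wreath product. By the Kaloujnine--Krasner embedding we may assume that
$H\leq G$ and $HB=G$. Let $t\in H^n$ generate $H$, write $t_i\in Bk_i$ with
$k_i\in K$, and take the word $w$ belonging to $G$ and $n$. The $k_i$ generate
$K$, so $w(k_1,\ldots,k_n)=1$. Since $B$ is abelian,
\begin{equation*}
\psi(b_1,\ldots,b_n)=w(b_1k_1,\ldots,b_nk_n)
\end{equation*}
is a homomorphism $B^n\rightarrow B$.

A proper subgroup $V<G$ with $VB=G$ contains all the $b_ik_i$ with probability
$|G:V|^{-n}$. So, if $n$ is large, the $b_ik_i$ fail to generate $G$ with
probability less than $1/(2|B|)$. The kernel of $\psi$ has density at least
$1/|B|$. Hence some generating tuple of $G$ satisfies $w$, and $G\in\X$. But
then all generating tuples do. So the kernel has density more than $1/2$, and
$\psi$ is trivial. In particular $w(t)=1$, that is, $H\in\X$.
\end{proof}

\bigskip

The remaining groups come from Lie algebras. Let
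$\log(e^Xe^Y)=\sum_{r\geq1}H_r(X,Y)$ be the Hausdorff series, with $H_r$
homogeneous of degree $r$. Then $p^{r-1}H_r$ is a Lie polynomial with
$p$-integral coefficients \cite[Ch.~II, \S8]{bour}. Let $\g$ be a Lie algebra
over $\Z_p$, free of finite rank. The series defines a group law $\ast$ on
$p^2\g$, in which the $m$-th power of $x$ is $mx$.

We use the following facts from \cite[Chapters 4 and 9]{DDMS}. A submodule
$L\subseteq p^2\g$ with $[L,L]\subseteq p^2L$ is a uniform pro-$p$ group under
$\ast$. Each $p^kL$ is a normal subgroup, and its cosets are the additive
cosets. The Frattini quotient of $L$ is the additive group $L/pL$. Conjugation
by $x\in L$ acts as $\exp(\ad x)$.

The next lemma is a quantitative form of the familiar inversion of the
Hausdorff formula. Its point is that the loss does not depend on the number of
variables.

\begin{lemma}
\label{word}Let $f$ be a Lie polynomial over $\Z_p$ in $s$ variables and let
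$D\geq2$. There is a word $u\in F_s$ such that for all
$y=(y_1,\ldots,y_s)\in(p\g)^s$,
\begin{equation*}
u(p^2y_1,\ldots,p^2y_s)\equiv p^{2D}f(y)\pmod{p^{3D+1}\g}.
\end{equation*}
In particular, $f(y)\notin p^D\g$ implies $u(p^2y)\notin p^{3D}\g$.
\end{lemma}

\begin{proof}
Let $\fr$ be the free Lie algebra over $\Z_p$ on $Y_1,\ldots,Y_s$, completed
with respect to degree. Let $\fr_{>j}$ consist of the series whose terms all
have degree greater than $j$. By the bound on $H_r$, each $p^i\fr$ with
$i\geq1$ is a group under $\ast$. Let $\Theta$ be the abstract subgroup
generated by the $p^2Y_i$.

Write the group commutator as $[X,Y]+\sum_{r\geq3}K_r(X,Y)$ with $K_r$
homogeneous of degree $r$. As $p\fr$ is a group (take two generators),
$p^{r-1}K_r$ has $p$-integral coefficients. Let $m,m'$ be Lie monomials of
degrees $i,j$, and let $a\in p^{2i}(m+\fr_{>i})$ and
$b\in p^{2j}(m'+\fr_{>j})$. Every nonzero monomial of $K_r$ involves both
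letters, so for $r\geq3$ we have
\begin{equation*}
K_r(a,b)\in p^{2i+2j+2(r-2)-(r-1)}\fr_{>i+j}\subseteq p^{2i+2j}\fr_{>i+j}.
\end{equation*}
By induction, $\Theta$ meets $p^{2j}(m+\fr_{>j})$ for every monomial $m$ of
degree $j$. If $j\leq D$, taking a power shows that $\Theta$ meets
$p^{2D}(m+\fr_{>j})$.

On $p^{2D}\fr$ the law $\ast$ agrees with addition modulo
$p^{4D-1}\fr\subseteq p^{3D+1}\fr$. So the image of $\Theta\cap p^{2D}\fr$ in
the finite group
\begin{equation*}
p^{2D}\fr/(p^{3D+1}\fr+p^{2D}\fr_{>D})
\end{equation*}
is an additive subgroup. By downward induction on $j$ it is the whole group.
Choose $u$ such that $u(p^2Y)$ represents $p^{2D}f$, and substitute $y_i$ for
$Y_i$. This substitution respects $\ast$ and maps $\fr_{>D}$ into $p^{D+1}\g$.
\end{proof}

\bigskip

We can now treat solvable groups. Here an element of order $3$ supplies the
direction in which to count.

\bigskip

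\begin{proof}[Proof of Theorem \ref{solv}]
Let $\g=\Z_2^3$ with the cross product, let $\tau(a,b,c)=(c,a,b)$, and put
\begin{equation*}
L=8\g,\qquad\Gamma=L\rtimes\langle\tau\rangle,\qquad
M=\lfloor2\log_2n\rfloor,\qquad G=\Gamma/2^{15M}\g.
\end{equation*}
Then $G$ is $4$-generated, $|G|<2^{45M}\leq n^{90}$ and $\binom n2<2^M$. Let
$\rho:\Gamma\rightarrow\mathrm{Aut}(\g)$ be the linear action given by
conjugation on $L$. Note that $\rho(L)$ is trivial modulo $2$.

Let $J=(1+\tau+\tau^2)/3$, so that $1-J$ projects onto the plane $a+b+c=0$. The
map $x\mapsto(1-J)(x/8)\bmod2$ on $L$ extends to an epimorphism
$\Gamma\rightarrow\mathbb{F}_2^2\rtimes\langle\tau\rangle\cong\mathrm{Alt}(4)$,
which factors through $G$. We construct a word $w$ that is nontrivial in $G$ on
every tuple $x\in\Gamma^n$ whose image generates $\mathrm{Alt}(4)$. This
suffices, as then $P(G,w)\leq3^{-n}+4\cdot4^{-n}\leq e^{-n}$.

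Let $h$ be the $2$-part of $|\mathrm{GL}_3(\Z/2^M\Z)|$, and define
\begin{gather*}
\sigma_i=\rho(x_i)^h,\qquad J_i=(1+\sigma_i+\sigma_i^2)/3,\qquad
S_i=\big((1-J_i)J_1\cdots J_{i-1}\big)^M,\\
S=\sum_iS_i,\qquad T=\sum_i\sigma_iS_i.
\end{gather*}
For $i<j$ let $c_{ij}\in L$ be the group commutator of $x_i$ and $x_j$, and put
$u_{ij}=S(c_{ij}/8)$ and $u'_{ij}=T(c_{ij}/8)$. The polynomial
\begin{equation*}
\Phi(X)=\sum_{l=M}^{2M-1}\binom{2M-1}{l}X^l(1-X)^{2M-1-l}
=\sum_{l=1}^{2M-1}\Phi_lX^l
\end{equation*}
is $0$ modulo $2^M$ at even numbers and $1$ modulo $2^M$ at odd numbers. (Such
modulus amplifying polynomials are standard in circuit complexity, see
\cite{BT}.) Put
\begin{equation*}
f=2^{4M}\sum_{i<j}\sum_{l=1}^{2M-1}\Phi_l\,
(\ad u_{ij}\ad u'_{ij})^{l-1}(u_{ij}\times u'_{ij}).
\end{equation*}
The operators $S$ and $T$ are fixed noncommutative polynomials over $\Z_2$ in
the $\rho(x_i)$, and each summand has degree less than $4M$ in
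$u_{ij},u'_{ij}$. Hence $f$ is a fixed Lie polynomial over $\Z_2$ in the
vectors $c/4\in2\g$, where $c$ runs over the conjugates of the $c_{ij}$ by a
fixed finite set of words in $x$. By Lemma \ref{word} with $D=5M$, it remains to
show that $f\notin2^{5M}\g$ when the image of $x$ generates $\mathrm{Alt}(4)$.

We compute modulo $2^M$. If $x_i\in L$ then $\sigma_i=J_i=1$. Otherwise
$\sigma_i$ has order $3$, so by Sylow's theorem it is conjugate to $\tau^{\pm1}$
under $\rho(\Gamma)$. In that case $J_i$ is an idempotent congruent to $J$
modulo $2$. Let $i_0$ be the first index with $x_{i_0}\notin L$. Then $S_i=0$ for
$i<i_0$. Also $S_i=0$ for $i>i_0$, being the $M$-th power of a matrix that
vanishes modulo $2$. Therefore $S=1-J_{i_0}$ and $T=\sigma_{i_0}S$.

Write $\sigma_{i_0}=g\tau^{\varepsilon}g^{-1}$ with $g\in\rho(\Gamma)$ and
$\varepsilon=\pm1$, and put $z=\varepsilon g(1,1,1)$. Each $u_{ij}$ has the
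form $g(a,b,-a-b)$. With $q_{ij}=a^2+ab+b^2$, direct calculation gives
\begin{equation*}
u_{ij}\times u'_{ij}=q_{ij}z,\qquad u_{ij}\times(u'_{ij}\times z)=q_{ij}z.
\end{equation*}
Here $q_{ij}$ is odd if and only if $u_{ij}\not\equiv0\pmod 2$, that is, if and
only if $c_{ij}$ is nontrivial in $\mathrm{Alt}(4)$. If $\nu$ is the number of
such pairs, then
\begin{equation*}
2^{-4M}f\equiv\sum_{i<j}\Phi(q_{ij})z\equiv\nu z\pmod{2^M}.
\end{equation*}
Since $0<\nu<2^M$ and $z\not\equiv0\pmod 2$, this is nonzero.
\end{proof}

\bigskip

We turn to $p$-groups. Fix $p$ and a prime $\ell>\max(p,10)$. From now on, all
implied constants depend only on $p$ and $\ell$. Let $E=\Q_p(\pi)$ with
$\pi^\ell=p$, and let $\OO=\Z_p[\pi]$ be its ring of integers. Let $v$ be the
valuation with $v(p)=1$. For a vector or a matrix, $v$ is the minimum over the
entries. The residue field is $\mathbb{F}_p$, so $E$ contains no nontrivial
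$\ell$-th root of unity and has no nontrivial automorphism over $\Q_p$. Since
$\ell$ is prime, each $\gamma\in E$ is therefore the only root in $E$ of its
minimal polynomial.

Let $\g=\OO^3$ with the cross product, regarded as a Lie algebra over $\Z_p$.
A \emph{Lie map} is a map $\g^s\rightarrow\g$ given by a Lie polynomial over
$\Z_p$ without linear terms. A \emph{Lie matrix} is a map
$\g^s\rightarrow M_3(\OO)$ whose columns are Lie maps. The following is well
known from Razmyslov's work on $\mathfrak{sl}_2$ (see \cite{raz}).

\begin{lemma}
\label{scalar}If $a,b,c$ are Lie polynomials over $\Z_p$ and $f$ is a Lie map,
then $p(a\cdot b)f$ and $p\det(a,b,c)f$ are Lie maps.
\end{lemma}

\begin{proof}
Every $3\times3$ matrix $R$ satisfies
\begin{equation*}
(\mathrm{tr}\,R)(x\times y)=Rx\times y+x\times Ry+R^{T}(x\times y).
\end{equation*}
For $R=\ad a\ad b$ we have $\mathrm{tr}\,R=-2a\cdot b$ and $R^T=\ad b\ad a$. As
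$p/2\in\Z_p$, this gives the first claim. The second follows from
$\det(a,b,c)=(a\times b)\cdot c$.
\end{proof}

\bigskip

The next lemma provides a lattice in which a certain basis can be recognized,
up to sign and a small error, from its scalar products.

\begin{lemma}
\label{start}There exist an open $\Z_p$-submodule $L\subseteq p^3\g$ with
$[L,L]\subseteq p^2L$, a Lie matrix $A$ in three variables, a nonsingular
$B\in M_3(\OO)$ and an integer $e\geq1$ with the following properties. For all
$x\in L^3$ the matrix $B^{-1}A(p^{-2}x)$ is congruent to $I$ or to $0$ modulo
$p^{10}$. It is congruent to $I$ on some coset of $(p^eL)^3$ in $L^3$.
\end{lemma}

\begin{proof}
Let
\begin{equation*}
W=\begin{pmatrix}1&\pi&\pi^3\\0&1&\pi^5\\0&0&1\end{pmatrix},\qquad
\Delta=W^TW.
\end{equation*}
The entries $\Delta_{ij}$ with $i\leq j$ are $1$, $\pi$, $\pi^3$, $1+\pi^2$,
$\pi^4+\pi^5$ and $1+\pi^6+\pi^{10}$. They are linearly independent over
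$\Q_p$. Let $q_{ij}\in\Z_p[X]$ be their minimal polynomials.

Suppose that $g\in M_3(\Z_p)$ and $q_{ij}((g^T\Delta g)_{ij})=0$ for all
$i\leq j$. Then $g^T\Delta g=\Delta$. By linear independence, $g^TSg=S$ for
every symmetric $S\in M_3(\Q_p)$, so $g=\pm I$. By compactness there is
$e\geq10$ such that the congruences
$q_{ij}((g^T\Delta g)_{ij})\equiv0\pmod{p^e}$ force
$g\equiv\pm I\pmod{p^{10}}$. Put
\begin{equation*}
\Lambda=W\Z_p^3+p^e\g,\qquad L=p^{e+3}\Lambda.
\end{equation*}
Then $[L,L]\subseteq p^{2e+6}\g\subseteq p^3L$. Call a matrix $Y$ with columns
$y_1,y_2,y_3\in\Lambda$ \emph{standard} if
$q_{ij}(y_i\cdot y_j)\equiv0\pmod{p^e}$ for all $i\leq j$. A standard matrix is
congruent to $\pm W$ modulo $p^{10}$, and every $Y\equiv W\pmod{p^e}$ is
standard.

For each $j\geq0$ there is $\chi_j\in\Q_p[X]$ that maps $\pi^j\OO$ into
$1+\pi\OO$ and the rest of $\OO$ into $\pi\OO$. Indeed, take $\chi_0=1$ and
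\begin{equation*}
\chi_{j+1}=\chi_j^{\,m}\big(1-(X^\ell/p^j)^{p-1}\big),
\end{equation*}
where $m$ is large enough for the product to lie in $\pi\OO$ on
$\OO\setminus\pi^j\OO$. Let $h\geq10\ell$ be a multiple of
$|(\OO/p^{10}\OO)^\times|$. Then
\begin{equation*}
\Psi(Y)=\prod_{i\leq j}\chi_{e\ell}\big(q_{ij}(y_i\cdot y_j)\big)^h
\end{equation*}
is congruent modulo $p^{10}$ to $1$ if $Y$ is standard, and to $0$ otherwise.

Let $\cof Y=(y_2\times y_3,\,y_3\times y_1,\,y_1\times y_2)$, and note that
$\cof(-W)=\cof W\in\mathrm{GL}_3(\OO)$. Define
\begin{equation*}
A(p^{e+1}Y)=p^a\Psi(Y)\cof Y,\qquad B=p^a\cof W.
\end{equation*}
By Lemma \ref{scalar}, $A$ is a Lie matrix if $a$ is large enough. The required
congruences follow on writing $x=p^{e+3}Y$.
\end{proof}

\bigskip

We say that $A_1,\ldots,A_N\in M_3(\OO)$ are \emph{$c$-aligned of level at most
$b$} if there is $B\in M_3(\OO)$ with $v(\det B)\leq b$ such that every
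$B^{-1}A_i$ is congruent to $I$ or to $0$ modulo $p^c$, and $I$ occurs at least
once. The key step shortens such a list from $N$ terms to a power of $\log N$
terms. It does so by a formula that involves neither $B$ nor the positions where
$I$ occurs.

\begin{lemma}
\label{compress}Let $4\leq c\leq10$, $N\geq2$ and $M=\lceil\log_2N\rceil$. For
any Lie matrices $A_1,\ldots,A_N$ there are Lie matrices $A'_1,\ldots,A'_{N'}$
in the same variables, with $2\leq N'\leq(2M+1)^9$, such that the following
holds. At every point where the $A_i$ are $c$-aligned of level at most $b$, the
$A'_i$ are $(c-3)$-aligned of level $O((b+1)M)$.
\end{lemma}

\begin{proof}
We use multi-indices $\alpha\in\Z_{\geq0}^9$, so that $X^\alpha$ is a monomial
in the nine entries of a matrix $X$. Note that $v(\alpha!)\leq|\alpha|$. Put
$\lambda=c-2$. For $|\alpha|\leq2M$ define
\begin{gather*}
\phi_\alpha(U,V)=(\det U)^{3M-|\alpha|}(\det V)^{3M}
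\big(\adj(U)V-(\det U)I\big)^\alpha,\\
t_\alpha=\kappa_\alpha\sum_{i,j}\phi_\alpha(A_i,A_j),\qquad
C_\alpha=\kappa_\alpha\sum_{i,j}\phi_\alpha(A_i,A_j)A_i,
\end{gather*}
where $\kappa_\alpha=p^{(2c+6)M-\lambda|\alpha|}/\alpha!\in p^{6M}\Z_p$. Fix a
multiple $h\geq10\ell$ of $|(\OO/p^{10}\OO)^\times|$. The new list is
\begin{equation*}
A'_\alpha=t_\alpha^{h-1}C_\alpha\qquad(|\alpha|\leq2M).
\end{equation*}
By Cramer's rule, $\phi_\alpha(U,V)$ is an integral form of degree $6M$ in
determinants of triples of columns of $U$ and $V$. So the $A'_\alpha$ are Lie
matrices by Lemma \ref{scalar}.

Consider a point where the $A_i$ are aligned by $B$. Put $\delta=\det B$ and
$U_i=B^{-1}A_i$. Then
\begin{equation}
\phi_\alpha(A_i,A_j)=\delta^{6M}\phi_\alpha(U_i,U_j).  \label{homog}
\end{equation}
Let $\Omega\neq\emptyset$ be the set of indices with $U_i\equiv I\pmod{p^c}$.
For $i\in\Omega$ write $U_i=I+X_i$. For all $\alpha$ let
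\begin{equation*}
\mu_\alpha=\sum_{i\in\Omega}\frac{X_i^\alpha}{\alpha!},\qquad\text{and put}\qquad
r=\min_\alpha\big(v(\mu_\alpha)-\lambda|\alpha|\big).
\end{equation*}
We have $v(\mu_\alpha)-\lambda|\alpha|\geq|\alpha|$. Also $\mu_0=|\Omega|$ is an
integer between $1$ and $2^M$. Hence $0\leq r\leq M$.

The coefficients of the series
$g(\xi)=\sum_\alpha p^{-\lambda|\alpha|}\mu_\alpha\xi^\alpha$ tend to zero, and
their least valuation is $r$. After division by an element of valuation $r$, the
series reduces modulo $\pi$ to a nonzero polynomial. A product of nonzero
polynomials over a field is nonzero, so the least valuation of a coefficient of
$g(-\xi)g(\xi)$ is exactly $2r$. These coefficients are
\begin{equation*}
s_\alpha=p^{-\lambda|\alpha|}\sum_{i,j\in\Omega}\frac{(X_j-X_i)^\alpha}{\alpha!}.
\end{equation*}
Since $v(s_\alpha)\geq|\alpha|$ and $2r\leq2M$, we obtain
\begin{equation}
\min_{|\alpha|\leq2M}v(s_\alpha)=2r.  \label{gauss}
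\end{equation}

We claim that for $|\alpha|\leq2M$, up to errors of valuation at least $2r+c-3$,
\begin{equation}
\frac{p^{-\lambda|\alpha|}}{\alpha!}\sum_{i,j}\phi_\alpha(U_i,U_j)\equiv s_\alpha,
\qquad
\frac{p^{-\lambda|\alpha|}}{\alpha!}\sum_{i,j}\phi_\alpha(U_i,U_j)U_i\equiv s_\alpha I.
\label{claim}
\end{equation}
If $i\notin\Omega$ then $v(\det U_i)\geq3c$. So a term with $i$ or $j$ outside
$\Omega$ contributes an error of valuation at least
\begin{equation*}
3cM-2(\lambda+1)M=(c+2)M\geq2r+c.
\end{equation*}

For the other terms we need an estimate. Let $Z(X,X')$ be a polynomial with
integer coefficients in the entries of two matrices, all of whose terms have
degree at least $m$. Then for every $\eta$,
\begin{equation}
v\bigg(\sum_{i,j\in\Omega}Z(X_i,X_j)\frac{(X_j-X_i)^\eta}{\eta!}\bigg)
\geq2r+\lambda(|\eta|+m).  \label{est}
\end{equation}
Indeed, for $Z=X^\gamma X'^{\gamma'}$ the sum equals
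\begin{equation*}
\sum_{\eta_1+\eta_2=\eta}(-1)^{|\eta_1|}\frac{(\eta_1+\gamma)!}{\eta_1!}\,
\frac{(\eta_2+\gamma')!}{\eta_2!}\,\mu_{\eta_1+\gamma}\,\mu_{\eta_2+\gamma'},
\end{equation*}
and both fractions are integers.

For $U=I+X$ and $V=I+X'$ we have
\begin{equation*}
\adj(U)V-(\det U)I=\adj(U)(X'-X)=(X'-X)+Y,
\end{equation*}
where the entries of $Y$ are integer polynomials whose terms have degree at
least $2$. Therefore
\begin{equation*}
\frac{\phi_\alpha(U,V)}{\alpha!}=(1+Z_0)\sum_{\beta\leq\alpha}
\frac{Y^\beta}{\beta!}\,\frac{(X'-X)^{\alpha-\beta}}{(\alpha-\beta)!},
\end{equation*}
where $Z_0$ is an integer polynomial without constant term. Sum this over
$i,j\in\Omega$ and multiply by $p^{-\lambda|\alpha|}$. By (\ref{est}), a summand
with $\beta\neq0$ contributes an error of valuation at least
\begin{equation*}
2r+\lambda|\beta|-v(\beta!)\geq2r+\lambda-1=2r+c-3.
\end{equation*}
The summand with $\beta=0$ gives $s_\alpha$, together with an error from $Z_0$ of
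valuation at least $2r+\lambda$. The extra factor $U_i=I+X_i$ in the second sum
of (\ref{claim}) only adds terms with one more factor $X$, and these have
valuation at least $2r+\lambda$ by the same estimate. This proves the claim.

Choose $\omega\in\OO$ with $v(\omega)=2r$, and put
$\theta=p^{(2c+6)M}\delta^{6M}\omega$ and $z_\alpha=s_\alpha/\omega$. By
(\ref{gauss}), the $z_\alpha$ lie in $\OO$ and one of them is a unit. By
(\ref{homog}) and (\ref{claim}), we have $t_\alpha/\theta\equiv z_\alpha$ and
$B^{-1}C_\alpha/\theta\equiv z_\alpha I$ modulo $p^{c-3}$. Hence
\begin{equation*}
(\theta^hB)^{-1}A'_\alpha\equiv z_\alpha^hI\pmod{p^{c-3}}.
\end{equation*}
By the choice of $h$, the right side is congruent to $I$ if $z_\alpha$ is a
unit, and to $0$ otherwise. Finally,
$v(\det(\theta^hB))\leq b+3h(2c+8+6b)M$.
\end{proof}

\bigskip

Once the list is short, we can afford to select its first large member.

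\begin{lemma}
\label{select}For any Lie matrices $A_1,\ldots,A_N$ there is a Lie map $f$ such
that $v(f)\leq3N(b+1)$ at every point where the $A_i$ are $1$-aligned of level
at most $b$.
\end{lemma}

\begin{proof}
Let $a_i$ be the first column of $A_i$ and put
$f=\sum_{i=1}^Np^i(p\det A_i)^Na_i$. This is a Lie map by Lemma \ref{scalar}.
With $B$, $\delta$ and $U_i$ as above,
\begin{equation*}
B^{-1}f=(p\delta)^N\sum_{i=1}^Np^i(\det U_i)^NB^{-1}a_i.
\end{equation*}
The $i$-th summand has valuation exactly $i$ if $U_i\equiv I\pmod p$, and more
than $N$ otherwise. So $v(B^{-1}f)\leq N(b+1)+N$. Now use
$v(f)\leq v(\adj(B)f)\leq b+v(B^{-1}f)$.
\end{proof}

\bigskip

\begin{proof}[Proof of Theorem \ref{pgroup}]
Take $L$, $A$ and $e$ from Lemma \ref{start}, and put
\begin{equation*}
d=3\ell,\qquad G=L/p^kL,\qquad n=\big\lfloor\exp\big(k/(\log k)^{3/2}\big)\big\rfloor.
\end{equation*}
Then $G$ is $d$-generated and has order $p^{dk}$.

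For each choice of $d$ of the $n$ letters, list all triples of words of length
at most $|L:p^eL|$ in these letters. This gives triples $u_1,\ldots,u_N$ with
$N=O(n^d)$. For $x\in L^n$ let
\begin{equation*}
y(x)=\big(p^{-2}u_1(x),\ldots,p^{-2}u_N(x)\big)\in(p\g)^{3N}.
\end{equation*}
Let $A_i$ be the Lie matrix on $\g^{3N}$ obtained by applying $A$ to the $i$-th
triple of variables.

Suppose that the image of $x$ generates $G$. Then some $d$ of the $x_i$ span
$L/pL$, and so they generate $L/p^eL$. Hence the triples $u_i(x)$ meet every
coset of $(p^eL)^3$ in $L^3$. By Lemma \ref{start}, the $A_i$ are $10$-aligned
of level $O(1)$ at $y(x)$.

Apply Lemma \ref{compress} three times, with $c=10$, $7$ and $4$. Write
$l_1=\log n$, $l_2=\log l_1$ and $l_3=\log l_2$. The three lists obtained have
lengths $O(l_1^9)$, $O(l_2^9)$ and $O(l_3^9)$. At $y(x)$ they have levels
$O(l_1)$, $O(l_1l_2)$ and $O(l_1l_2l_3)$, and the last one is $1$-aligned. Lemma
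\ref{select} now gives a Lie map $f$ and an integer $D\geq2$, both independent
of $x$, such that
\begin{equation*}
f(y(x))\notin p^D\g\qquad\text{and}\qquad
D=O(l_1l_2l_3^{10})=O\bigg(\frac{k(\log\log k)^{10}}{(\log k)^{1/2}}\bigg).
\end{equation*}

Let $u\in F_{3N}$ be the word that Lemma \ref{word} attaches to $f$ and $D$, and
let $w=u(u_1,\ldots,u_N)\in F_n$. Then $w(x)\notin p^{3D}\g$. For large $k$ we
have $3D\leq k$, so $w(x)\notin p^kL$. Thus no generating $n$-tuple of $G$
satisfies $w$.

The group $G$ has fewer than $p^d$ maximal subgroups, each of index $p$, so
$P(G,w)\leq p^{d-n}$. Finally,
\begin{equation*}
|G|^{1/(\log\log|G|)^2}=\exp\big(O(k/(\log k)^2)\big)=o(n),
\end{equation*}
which gives both inequalities of the theorem for large $k$.
\end{proof}

\bigskip

\noindent\textbf{Remark on one-relator groups.} Ab\'{e}rt asked whether a finite
solvable group $G$ is a quotient of every one-relator group on sufficiently many
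generators. By the bound (\ref{ns}) of Nikolov and Segal it is, and
$|G|(1+\log_2|G|)$ generators suffice, because $n$ random elements fail to
generate $G$ with probability less than $2^{|G|-n}$. Theorem \ref{solv} shows
that a positive power of $|G|$ can be necessary. Theorem \ref{pgroup} shows that
$|G|^{1/(\log\log|G|)^2}$ can be necessary even for $p$-groups.

\end{document}
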